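\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\diam}{diam}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\title{The zeta function of the Jacobi--Perron algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in every dimension $d$, the transfer operator of the Jacobi--Perron algorithm, its Fredholm determinant, and the zeta function of its periodic expansions continue meromorphically to the whole complex plane. This extends Mayer's theorem on the Gauss map to a system whose branches accumulate along a hypersurface rather than at a point. We further obtain a zero-free strip, and deduce that the number of periodic orbits whose associated unit is at most $X$ equals $\Li(X^{d+1})$ up to a power-saving error.
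\end{abstract}

\maketitle

\section{Introduction}

The Gauss map $x\mapsto 1/x-\lfloor 1/x\rfloor$ generates the regular continued fraction, and its periodic points are reduced quadratic irrationals. Much of their arithmetic is encoded by the operators
\[
L_sf(y)=\sum_{a\ge1}(a+y)^{-s}f\Big(\frac1{a+y}\Big),\qquad \Re s>1 .
\]
Mayer \cite{Mayer90} showed that $L_s$, acting on holomorphic functions, continues meromorphically to all $s\in\C$, and with it the zeta function of the periodic points. This is the basis of his formula for the Selberg zeta function of the modular group \cite{Mayer91}. For the related counting of quadratic irrationals, see \cite{Faivre,Pollicott}.

In this paper we obtain the corresponding results for the Jacobi--Perron algorithm \cite{Perron,Schweiger}. Fix $d\ge2$. For $x\in[0,1)^d$ with $x_1\ne0$, set
\[
Tx=\Big(\Big\{\frac{x_2}{x_1}\Big\},\dots,\Big\{\frac{x_d}{x_1}\Big\},\Big\{\frac1{x_1}\Big\}\Big),
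\]
where braces denote fractional parts. The algorithm stops if $x_1=0$. A periodic orbit $\gamma$ of $T$ determines the number $\eps(\gamma)=\prod_{x\in\gamma}x_1^{-1}>1$, which is an algebraic unit of degree at most $d+1$ (see \cite{Bernstein}). We put
\[
Z(s)=\prod_\gamma\big(1-\eps(\gamma)^{-s}\big)^{-1}.
\]
Theorems \ref{thm:main} and \ref{thm:count} below give the following.

\begin{thm}\label{thm:intro}
For every $d\ge2$, the product $Z(s)$ converges for $\Re s>d+1$ and extends to a meromorphic function on $\C$. Moreover, there is $c=c(d)>0$ such that
\[
\#\{\gamma:\eps(\gamma)\le X\}=\Li(X^{d+1})+O(X^{d+1-c}).
\]
\end{thm}

Transfer operators for this algorithm go back to Mayer \cite{Mayer84} and to Broise \cite{Broise}, who proved that the invariant density is piecewise analytic. More recently, Berth\'e, Cantrell, Lee and Pollicott \cite{BCLP} obtained limit laws for rational orbits. The series defining the operator converges only for $\Re s>d$. To our knowledge, neither a continuation beyond that half-plane nor a power-saving count of periodic expansions was previously known for any $d\ge2$.

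The difficulty lies in the way the branches accumulate. For the Gauss map they tend to the point $0$, and Mayer subtracts a Taylor polynomial of $f$ at that point. The Jacobi--Perron branches accumulate on the entire face $x_1=0$, and subtracting finitely many functions cannot make a general $f$ vanish there. We instead show that the digits leading from one cell of the finite range partition to another fill out a simplicial cone. Each slice of the cone gives a Riemann sum over a simplex in that face. These sums have complete asymptotic expansions, whose coefficients turn out to be operators of finite rank.

\subsection{Setting and Results}

Write $h=d+1$. A \emph{digit} is a vector $a\in\Z^d$ with $a_d\ge1$ and $0\le a_i\le a_d$. Its inverse branch is
\[
\phi_a(y)=\frac{(1,\,a_1+y_1,\,\dots,\,a_{d-1}+y_{d-1})}{a_d+y_d}.
\]
The hyperplanes $y_i=y_j$ cut $(0,1)^d$ into $d!$ open simplices $\Delta_\sigma$, which we call \emph{cells}. Let $A(\sigma)$ be the set of digits such that, for $i<d$, the equality $a_i=a_d$ holds only if $y_i<y_d$ on $\Delta_\sigma$. For $a\in A(\sigma)$, the map $\phi_a$ sends $\Delta_\sigma$ into a single cell, denoted $\Delta_{a\sigma}$ (Lemma \ref{lem:cone}).

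Given bounded domains $D_\sigma\subset\C^d$, let $\HH_j$ be the Hilbert space of tuples $f=(f_\sigma)$, where $f_\sigma$ is a holomorphic $j$-form on $D_\sigma$ with square-integrable coefficients. For $0\le j\le d$, define
\begin{equation}\label{eq:L}
(L_{s,j}f)_\sigma=\sum_{a\in A(\sigma)}(a_d+y_d)^{-s}\,\phi_a^*f_{a\sigma},
\end{equation}
using the principal branch of the power. We abbreviate $L_{s,0}$ to $L_s$.

\begin{thm}\label{thm:main}
There are bounded connected open sets $D_\sigma\supset\overline{\Delta_\sigma}$ for which the following hold.
\begin{enumerate}
\item The series \eqref{eq:L} defines a trace-class operator on $\HH_j$ when $\Re s>d$.
\item The map $s\mapsto L_{s,j}$ extends meromorphically to $\C$ in trace norm. Its poles are simple, lie at integers $s\le d$, and have residues of finite rank.
\item The function $F_j(s)=\det(I-L_{s,j})$ is meromorphic on $\C$ and holomorphic away from the integers $s\le d$.
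\item For $\Re s>h$, the product $Z(s)$ converges and $Z(s)=\prod_{j=0}^dF_j(s)^{(-1)^{j+1}}$.
\end{enumerate}
\end{thm}

\subsection{An Example}

When $d=2$ there are two cells, $\Delta_+=\{y_1<y_2\}$ and $\Delta_-=\{y_1>y_2\}$, and
\[
(L_sf)_\pm(y)=\sum_{b\ge1}\frac1{(b+y_2)^{s}}\bigg[f_-\Big(\frac{1}{b+y_2},\frac{y_1}{b+y_2}\Big)+\sum_{a=1}^{b_\pm}f_+\Big(\frac1{b+y_2},\frac{a+y_1}{b+y_2}\Big)\bigg],
\]
where $b_+=b$ and $b_-=b-1$. The inner sum equals $b\int_0^1f_+(0,u)\,du+O(1)$. Thus $L_s$ does have a pole at $s=2$, and the residue sends $f$ to the constant $\int_0^1f_+(0,u)\,du$.

\subsection{Open Problems}

For the Gauss map, the Fredholm determinant detects Maass cusp forms and the zeros of the Riemann zeta function. We do not know a spectral interpretation of the zeros of the $F_j$. Our results count the periodic expansions that exist, and do not address Jacobi's question of which algebraic vectors have one.

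\subsection{Outline and Notation}

Section \ref{sec:prelim} collects the analytic tools. Section \ref{sec:range} describes the digits and the periodic points. We prove Theorem \ref{thm:main} in Section \ref{sec:proof} and count periodic orbits in Section \ref{sec:count}. The letters $C$ and $c$ denote positive constants that may depend on $d$ and change from line to line. We write $A\asymp B$ when $cB\le A\le CB$.

\section{Preliminary Facts}\label{sec:prelim}

\subsection{Traces and Determinants}

We use the following two results without proof.

\begin{thm}[\cite{Ruelle}; see \cite{BJ08b} for Bergman spaces]\label{thm:trace}
Let $D\subset\C^d$ be bounded, open and connected. Let $\phi:D\to D$ be holomorphic with $\overline{\phi(D)}\subset D$, and let $W$ be a bounded holomorphic matrix function on $D$. Then $\phi$ has a unique fixed point $x$. The operator $f\mapsto W\cdot(f\circ\phi)$ on square-integrable holomorphic vector functions is trace class, with trace $\tr W(x)/\det(I-D\phi(x))$.
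\end{thm}

\begin{thm}[{\cite[Chapters 3 and 5]{Simon}}]\label{thm:det}
The map $A\mapsto\det(I-A)$ is holomorphic on the trace-class operators of a Hilbert space, and vanishes exactly when $1$ is an eigenvalue of $A$. If $\mu_k(A)$ are the singular values, then $|\det(I-A)|\le\prod_k(1+\mu_k(A))$. For small $|z|$, we have $\det(I-zA)=\exp(-\sum_{n\ge1}z^n\tr (A^n)/n)$.
\end{thm}

\subsection{Riemann Sums on a Simplex}

Let $\Sigma=\{u\in\R^m:u_i\ge0,\ \sum u_i=1\}$. For $\nu\in\Z_{\ge0}^m$, write $|\nu|=\sum\nu_i$. The next lemma is a special case of the expansions in \cite{GS}. We include a proof because we need uniformity in $g$.

\begin{lemma}\label{lem:riemann}
There are continuous linear functionals $\lambda_k$ on $C^\infty(\Sigma)$ such that, for each $N$, there is $N'$ with
\[
\sum_{|\nu|=b}g(\nu/b)=\sum_{k<N}\lambda_k(g)\,b^{m-1-k}+O_N\big(\|g\|_{C^{N'}}\,b^{m-1-N}\big)\qquad(b\ge1).
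\]
\end{lemma}

\begin{proof}
The case $m=1$ is trivial. For $m>1$, take the partial sums of $\nu$ as coordinates, so that we sum over $0\le k_1\le\dots\le k_{m-1}\le k_m=b$. The Euler--Maclaurin formula gives, uniformly for integers $0\le K\le b$,
\[
\sum_{k=0}^KG\Big(\frac kb\Big)=b\int_0^{K/b}G+\frac{G(0)+G(K/b)}2+\sum_{1\le i\le N}\frac{B_{2i}}{(2i)!}\,b^{1-2i}\,G^{(2i-1)}\Big|_0^{K/b}+O\big(\|G\|_{C^{2N}}b^{1-2N}\big),
\]
where $B_{2i}$ are the Bernoulli numbers. Apply this to the sum over $k_1$, with $K=k_2$. The coefficient of each power of $b$ is a smooth function of the remaining variables $k_i/b$, and depends linearly and continuously on $g$. These variables take $O(b^{m-2})$ values, so the total error is acceptable. We conclude by induction on $m$.
\end{proof}

\section{Finite Range and Periodic Points}\label{sec:range}

It is classical that the cells form a Markov partition \cite{Broise,Schweiger}. We also need the shape of the sets $A(\tau,\sigma)=\{a\in A(\sigma):a\sigma=\tau\}$.

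\begin{lemma}\label{lem:cone}
For $y\in\Delta_\sigma$, we have $T^{-1}(y)=\{\phi_a(y):a\in A(\sigma)\}$, and each such $\phi_a$ maps $\Delta_\sigma$ into one cell. Every nonempty $A(\tau,\sigma)$ has the form
\[
\{a^0+\nu_1v_1+\dots+\nu_mv_m:\nu\in\Z_{\ge0}^m\},
\]
where $1\le m\le d$ and the $v_k$ are linearly independent vectors in $\{0,1\}^d$ with last coordinate $1$.
\end{lemma}

\begin{proof}
Let $a\in\Z^d$ and $z=a+y$. Then $\phi_a(y)$ is a preimage of $y$ exactly when $z_d>1$ and $0\le z_i<z_d$ for $i<d$. This says that $a\in A(\sigma)$.

The coordinates of $\phi_a(y)$ are ordered like the distinct positive numbers $1,z_1,\dots,z_{d-1}$. We have $z_i<1$ if and only if $a_i=0$. We have $z_i<z_j$ if and only if $a_j-a_i\ge e_{ij}$, where $e_{ij}=0$ if $y_i<y_j$ and $e_{ij}=1$ otherwise. Hence the order depends only on $a$ and $\sigma$.

Prescribing $\tau$ means prescribing a chain $1<z_{i_1}<\dots<z_{i_m}$ with $i_m=d$, together with an order on the other $z_i$, all of which are below $1$. For those other indices $a_i=0$, so their order is a condition on $\sigma$ and $\tau$ alone. The chain amounts to
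\[
a_{i_1}\ge1,\qquad a_{i_k}-a_{i_{k-1}}\ge e_{i_{k-1}i_k}\quad(2\le k\le m).
\]
Let $\nu_k$ be the slack in the $k$th inequality, and let $v_k$ be the indicator vector of $\{i_k,\dots,i_m\}$.
\end{proof}

Let $W_n(\sigma)$ be the set of words $w=a^1\cdots a^n$ with $a^n\in A(\sigma)$, $a^{n-1}\in A(a^n\sigma)$, and so on. The map $\phi_w=\phi_{a^1}\circ\dots\circ\phi_{a^n}$ sends $\Delta_\sigma$ into a cell $\Delta_{w\sigma}$. For fixed $n$, the \emph{cylinders} $\phi_w(\Delta_\sigma)$ are disjoint and cover the cube up to a null set.

Define a unimodular matrix $M_a$ by $M_a(y,1)=(1,a_1+y_1,\dots,a_d+y_d)$, and put $M_w=M_{a^1}\cdots M_{a^n}$. The columns of $M_w$ are $P_{n-d},\dots,P_n$, where $P_{-d},\dots,P_0$ is the standard basis and
\begin{equation}\label{eq:rec}
P_{k+1}=P_{k-d}+\sum_{i=1}^da_i^{k+1}P_{k-d+i}.
\end{equation}
Let $q_k$ be the last coordinate of $P_k$, and write $q_w=q_n$. The $q_k$ are nondecreasing, so
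\begin{equation}\label{eq:ratio}
a_d^{k+1}q_k\le q_{k+1}\le h\,a_d^{k+1}q_k,\qquad q_{k+1}\ge2q_{k-d}.
\end{equation}
The last row of $M_w$ is therefore $q_w(\eta_w,1)$ for some $\eta_w\in[0,1]^d$. With $\ell_w(y)=q_w(1+\eta_w\cdot y)$, we have
\[
M_w(y,1)=\ell_w(y)\,(\phi_w(y),1),\qquad|\det D\phi_w|=\ell_w^{-h},\qquad q_w\le\ell_w\le hq_w\quad\text{on }\overline{\Delta_\sigma}.
\]
Note that $\ell_w$ is the product of the factors $a_d+y_d$ along the word.

The following estimate comes from Perron's convergence argument (see \cite{Schweiger}).

\begin{lemma}\label{lem:contract}
There is $\theta\in(0,1)$ such that $\|D\phi_w\|\le C\theta^n$ on $\overline{\Delta_\sigma}$ for all $w\in W_n(\sigma)$. Also, the entries of $M_w$ lie in $[0,q_w]$.
\end{lemma}

\begin{proof}
For $k\ge0$, write $P_k=q_k(r_k,1)$. Then $r_k=\phi_{a^1\cdots a^k}(0)$. Since $0$ is in the closure of every cell, $r_k\in[0,1]^d$. This proves the second claim.

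For $k\ge d$, let $R_k$ be the convex hull of $r_{k-d},\dots,r_k$. By \eqref{eq:rec} and \eqref{eq:ratio}, $r_{k+1}$ is a convex combination of these points in which $r_k$ has weight at least $1/h$. Consequently each of $r_k,\dots,r_{k+d}$ is such a combination with weight at least $h^{-d}$ on $r_k$. It follows that $\diam R_{k+d}\le(1-h^{-d})\diam R_k$.

For $n\ge d$, we have $\phi_w(y)\in R_n$ and
\[
\partial_i\phi_w(y)=\frac{q_{n-h+i}}{\ell_w(y)}\big(r_{n-h+i}-\phi_w(y)\big),
\]
which has length at most $\diam R_n$. Shorter words are handled by the chain rule and the identities
\begin{equation}\label{eq:deriv}
\partial_i\phi_a=x_1\mathbf e_{i+1}\quad(i<d),\qquad\partial_d\phi_a=-x_1x,\qquad\text{where }x=\phi_a(y).\qedhere
\end{equation}
\end{proof}

Put $S_n(u)=\max_\sigma\sum_{w\in W_n(\sigma)}q_w^{-u}$.

\begin{lemma}\label{lem:sums}
There is $C_0$ such that $S_n(h-\delta)\le Ce^{C_0\delta n}$ for $0\le\delta\le\frac12$. For $u>h$, the sequence $S_n(u)$ decays exponentially.
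\end{lemma}

\begin{proof}
The cylinder $\phi_w(\Delta_\sigma)$ has volume $\asymp q_w^{-h}$, so $S_n(h)\le C$. Next, $q_w\ge\prod_ka_d^k$, and there are $(b+1)^{d-1}$ digits with $a_d=b$, so $S_n(h-\frac12)\le C^n$. H\"older's inequality gives the first claim. The second follows from $q_w\ge2^{\lfloor n/h\rfloor}$.
\end{proof}

A Markov coding can miscount periodic points lying on the walls of the cells. This does not happen here.

\begin{lemma}\label{lem:periodic}
If $w\in W_n(\sigma)$ and $w\sigma=\sigma$, then $\phi_w$ has a unique fixed point in $\overline{\Delta_\sigma}$, and it lies in $\Delta_\sigma$. This gives a bijection between such pairs $(\sigma,w)$ and the fixed points of $T^n$.
\end{lemma}

\begin{proof}
We first observe that an infinite $T$-orbit lies in the open cells. Indeed, if $x_j=0$, then $(T^{j-1}x)_1=0$ and the algorithm stops. If $x_i=x_j$ with $i<j$, then $(T^ix)_{j-i}=0$. By Lemma \ref{lem:cone}, each fixed point of $T^n$ therefore lies in a cell $\Delta_\sigma$, and its digits form a word $w\in W_n(\sigma)$ with $w\sigma=\sigma$.

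Conversely, take such a pair. A power of $\phi_w$ contracts the convex set $\overline{\Delta_\sigma}$, so $\phi_w$ has a unique fixed point there. We obtain a cycle of points, each in the closure of an assigned cell, and each of the form $x=\phi_a(y)$ with $y$ the next point.

No coordinate in the cycle vanishes. This is because $x_1>0$ always, while $x_j=0$ forces $y_{j-1}=0$.

Set $x_{d+1}=1$. Suppose that $x_i=x_j$ for some point of the cycle, where $i<j\le d+1$ and the $i$th coordinate is smaller than the $j$th on the assigned open cell. Choose $i$ minimal. If $i=1$, then $a_{j-1}+y_{j-1}=1$, and the strict inequality on the cell gives $a_{j-1}\ge1$. Thus $y_{j-1}=0$, which is impossible. If $i>1$, then $a_{i-1}+y_{i-1}=a_{j-1}+y_{j-1}$. The coordinates of $y$ lie in $(0,1]$, so $a_{i-1}=a_{j-1}$ and $y_{i-1}=y_{j-1}$. The strict inequality passes to the cell of $y$, contradicting minimality.

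Taking $j=d+1$, we see that no coordinate equals $1$. Hence $y=Tx$ throughout the cycle. The cycle is then an infinite $T$-orbit, so it lies in the assigned open cells and has digits $w$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

The proof has three steps. We first thicken the cells so that every branch maps into a fixed compact set, which turns pointwise estimates into trace-norm estimates. We then sum over the cones of Lemma \ref{lem:cone} one slice at a time. Finally, we compute traces and apply Ruelle's cancellation between forms of different degrees \cite{Ruelle}.

\subsection{Complex Neighborhoods: Part (1)}

We attach one space of holomorphic functions to each cell, as is done for other finite range systems by Hensley \cite{Hensley} and Lukyanenko--Vandehey \cite{LV}. The two lemmas below adapt arguments of Bandtlow--Jenkinson \cite{BJ07,BJ08a}. Let $N_r(\sigma)$ be the open $r$-neighborhood of $\Delta_\sigma$ in $\C^d$.

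\begin{lemma}\label{lem:domains}
There are $r>0$, connected open sets $D_\sigma\subset N_{1/4}(\sigma)$, and compact sets $E_\sigma$ with $N_{r/2}(\sigma)\subset E_\sigma\subset D_\sigma$, such that $\phi_a(D_\sigma)\subset E_{a\sigma}$ for all $a\in A(\sigma)$.
\end{lemma}

\begin{proof}
On the complex $\frac12$-neighborhood of the cube we have $\Re(a_d+y_d)\ge a_d/2$. So on that set the $\phi_a$ have uniformly bounded second derivatives and a common Lipschitz constant $\Lambda\ge1$. Choose $n$ such that $\|D\phi_w\|\le\frac14$ on $\overline{\Delta_\sigma}$ for $w\in W_n(\sigma)$. Then choose $r$ so small that $(\Lambda^n+1)r<\frac14$ and $\|D\phi_w\|\le\frac12$ on $N_r(\sigma)$ for these words. Thus $\phi_w(N_r(\sigma))\subset N_{r/2}(w\sigma)$.

Set $\delta_0=0$ and $\delta_{k+1}=\Lambda\delta_k+g$, where $g>0$ is small enough that $\delta_n\le r/2$. Writing $B(\delta)$ for the closed ball of radius $\delta$ about $0$, define
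\[
D_\tau=\bigcup_{0\le k<n}\ \bigcup_{\sigma}\ \bigcup_{w\in W_k(\sigma),\,w\sigma=\tau}\big(\phi_w(N_r(\sigma))+B(\delta_k)\big).
\]
Each set in this union is open, connected, contained in $N_{1/4}(\tau)$, and meets $\Delta_\tau$. The term $k=0$ is $N_r(\tau)$.

If $y$ lies in the set indexed by $(k,\sigma,w)$ and $a\in A(\tau)$, then
\[
\phi_a(y)+B(g)\subset\phi_{aw}(N_r(\sigma))+B(\delta_{k+1}).
\]
The right side lies in $D_{a\tau}$: by definition if $k+1<n$, and because it lies in $N_r(a\tau)$ if $k+1=n$. We may therefore take $E_\tau$ to be the set of points at distance at least $g$ from the complement of $D_\tau$.
\end{proof}

For $f\in\HH_j$, put $|f|_*=\max_\sigma\sup_{E_\sigma}|f_\sigma|$. For an operator $A$ on $\HH_j$, let $\|A\|_*$ be the least $M\in[0,\infty]$ such that $\|Af\|\le M|f|_*$ for all $f$.

\begin{lemma}\label{lem:singular}
We have $\mu_k(A)\le C\|A\|_*\exp(-ck^{1/d})$. In particular, the trace norm of $A$ is at most $C\|A\|_*$.
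\end{lemma}

\begin{proof}
Cover each $E_\sigma$ by finitely many balls whose doubles have closure in $D_\sigma$. On the doubles, $|f_\sigma|\le C\|f\|$. The $f$ that vanish to order $p$ at all the centers form a subspace of codimension at most $Cp^d$. On this subspace the Schwarz lemma gives $|f|_*\le C2^{-p}\|f\|$. The min-max principle completes the proof.
\end{proof}

For $\Re s$ in a bounded interval, the term of \eqref{eq:L} with digit $a$ has $\|\cdot\|_*$-norm at most $Ce^{\pi|\Im s|/2}a_d^{-\Re s}$. Summing over digits proves part (1), and shows that $L_{s,j}$ is holomorphic in trace norm for $\Re s>d$. Together with Theorem \ref{thm:det} and Lemma \ref{lem:singular}, it also gives
\begin{equation}\label{eq:growth}
\log|F_j(s)|\le C(1+|\Im s|)^{h}\qquad(h-\tfrac12\le\Re s\le h+3).
\end{equation}

\subsection{Summation over Cones: Parts (2) and (3)}

By \eqref{eq:deriv}, $D\phi_a(y)$ is a polynomial in $\phi_a(y)$ that does not depend on $a$. Thus $L_{s,j}$ is multiplication by a fixed polynomial matrix, followed by $L_s$ on each coefficient. It suffices to continue $L_s$, and we may treat each nonempty $A(\tau,\sigma)$ separately.

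Write the digits of this set as $a=a^0+V\nu$, where $V$ has columns $v_1,\dots,v_m$. Let $L_s^{(b)}$ be the finite sum of the terms with $|\nu|=b$. It is entire in $s$. For $b\ge1$, put $t=1/b$, $u=\nu/b\in\Sigma$ and $z=a^0+y$. Since $(V\nu)_d=b$, we have $a_d+y_d=b(1+tz_d)$ and
\[
\phi_a(y)=\Psi(t,u,y):=\frac{\big(t,\ (Vu)_1+tz_1,\ \dots,\ (Vu)_{d-1}+tz_{d-1}\big)}{1+tz_d}.
\]
Therefore
\begin{equation}\label{eq:slice}
L_s^{(b)}f(y)=b^{-s}\sum_{|\nu|=b}G\Big(\frac1b,\frac\nu b,y\Big),\qquad G(t,u,y)=(1+tz_d)^{-s}f_\tau(\Psi(t,u,y)).
\end{equation}

The point $\Psi(0,u,y)$ does not depend on $y$. For $u\in\Sigma$ it is a limit of points of $\bigcup_a\phi_a(\Delta_\sigma)$, so it lies in $\overline{\Delta_\tau}$. Hence there is $t_0>0$ such that $\Psi(t,u,y)\in N_{r/2}(\tau)$ and $|tz_d|\le\frac12$ whenever $y\in D_\sigma$, $t\in\C$ satisfies $|t|<t_0$, and $u\in\C^m$ is within $t_0$ of $\Sigma$. On this region, $G$ is holomorphic and is $O(|f|_*)$. Here and below, estimates are locally uniform in $s\in\C$.

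Fix $N$. Taylor's theorem gives
\[
G(t,u,y)=\sum_{i<N}t^iG_i(u,y)+O(|t|^N|f|_*)\qquad(|t|\le t_0/2).
\]
By Cauchy's estimates, each $u$-derivative of $G_i$ is $O(|f|_*)$ on $\Sigma\times D_\sigma$. The variable $y$ enters $G$ only through the product $tz$, so \emph{$G_i$ is a polynomial in $y$ of degree at most $i$}. It is also a polynomial in $s$. Define
\[
B_k(s)f(y)=\sum_{i=0}^k\lambda_{k-i}\big(G_i(\cdot,y)\big).
\]
This operator is entire in $s$ and takes values in the polynomials of degree at most $k$ on $D_\sigma$. Applying Lemma \ref{lem:riemann} to \eqref{eq:slice}, we get
\[
L_s^{(b)}=\sum_{k<N}b^{m-1-k-s}B_k(s)+R_s^{(b)},\qquad\|R_s^{(b)}\|_*=O(b^{m-1-N-\Re s}).
\]
The finitely many $b<2/t_0$ are absorbed into the constant. For $\Re s>d$, summing over $b$ yields
\[
\sum_{b\ge0}L_s^{(b)}=L_s^{(0)}+\sum_{k<N}\zeta(s+k+1-m)\,B_k(s)+\sum_{b\ge1}R_s^{(b)},
\]
where $\zeta$ is the Riemann zeta function. By Lemma \ref{lem:singular}, the last series is holomorphic in trace norm for $\Re s>m-N$. The $k$th term of the middle sum has at most a simple pole, at $s=m-k$, with residue of finite rank. Since $N$ is arbitrary, part (2) follows.

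Near an integer $s_0\le d$, write $L_{s,j}=A(s)+R/(s-s_0)$, with $A$ holomorphic and $R$ of finite rank. The function $\det(I-A(s)-\xi R)$ is holomorphic in $(s,\xi)$. It is a polynomial in $\xi$ of degree at most the rank of $R$, as one sees by approximating $A(s)$ with finite-rank operators. Substituting $\xi=1/(s-s_0)$ proves part (3).

\subsection{Periodic Points: Part (4)}

Let $\Re s>h$. Expanding $L_{s,j}^n$ over words and applying Theorem \ref{thm:trace}, we obtain
\[
\tr L_{s,j}^n=\sum_\sigma\ \sum_{w\in W_n(\sigma),\,w\sigma=\sigma}\ell_w(x)^{-s}\,\frac{\tr\bigwedge^jD\phi_w(x)}{\det(I-D\phi_w(x))},
\]
where $x$ is the fixed point of $\phi_w$ in $\Delta_\sigma$. Lemma \ref{lem:contract}, applied to powers of $w$, shows that the eigenvalues of $D\phi_w(x)$ have modulus at most $\theta^n$. So $|\tr L_{s,j}^n|\le CS_n(\Re s)$, which decays exponentially. The series in Theorem \ref{thm:det} thus converges beyond $z=1$, and
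\begin{equation}\label{eq:logdet}
F_j(s)=\exp\Big(-\sum_{n\ge1}\frac{\tr L_{s,j}^n}n\Big)\qquad(\Re s>h).
\end{equation}
Now $\sum_j(-1)^j\tr\bigwedge^jA=\det(I-A)$. Also, $\ell_w(x)=\eps(\gamma)^k$ if $x$ lies on an orbit $\gamma$ of length $n/k$. By Lemma \ref{lem:periodic},
\[
\sum_{n\ge1}\frac1n\sum_{j=0}^d(-1)^j\tr L_{s,j}^n=\sum_\gamma\sum_{k\ge1}\frac{\eps(\gamma)^{-ks}}k,
\]
with absolute convergence. Exponentiating gives part (4) and completes the proof of Theorem \ref{thm:main}. \qed

\section{Counting the Periodic Expansions}\label{sec:count}

\begin{thm}\label{thm:count}
There is $\delta>0$ such that, in the half-plane $\Re s>h-\delta$, the function $Z$ has no zeros, and no poles other than a simple pole at $h$. For some $c>0$,
\[
\#\{\gamma:\eps(\gamma)\le X\}=\Li(X^h)+O(X^{h-c}).
\]
\end{thm}

\begin{proof}
We pass from spectral estimates to counting as Pollicott--Sharp \cite{PS} do for closed geodesics. The estimates for $L_s$ are proved afterwards.

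Suppose $j\ge1$, $\Re s\ge h-\delta$ and $L_{s,j}f=f$. Iterating and using Lemmas \ref{lem:contract} and \ref{lem:sums}, we get $\sup|f|\le C\theta^ne^{C_0\delta n}\sup|f|$, where the suprema are over the real cells. For small $\delta$, this forces $f$ to vanish on the cells, and hence on the connected sets $D_\sigma$. Thus $F_1,\dots,F_d$ have no zeros in this half-plane.

By Lemmas \ref{lem:line} and \ref{lem:high}, after decreasing $\delta$, the only zero of $F_0$ there is a simple zero at $h$. The first claim now follows from Theorem \ref{thm:main}.

For $|t|\ge3$, apply the Borel--Carath\'eodory theorem to $\log F_j$ on the disc of radius $1+\delta/2$ about $h+1+it$. Its real part is bounded above by \eqref{eq:growth}, and its value at the center is bounded by \eqref{eq:logdet}. With $\delta'=\delta/4$, this gives
\[
Z'(s)/Z(s)=O(|\Im s|^h)\qquad(h-\delta'\le\Re s\le h+1,\ |\Im s|\ge3).
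\]
Let $\psi(X)=\sum_{\gamma,\,k\ge1:\ \eps(\gamma)^k\le X}\log\eps(\gamma)$, and let $\psi_p$ be its $p$-fold integral from $0$, with $p=h+1$. Mellin inversion and a shift of contour to $\Re s=h-\delta'$ give
\begin{align*}
\psi_p(X)&=\frac{-1}{2\pi i}\int_{\Re s=h+1}\frac{Z'(s)}{Z(s)}\,\frac{X^{s+p}\,ds}{s(s+1)\cdots(s+p)}\\
&=\frac{X^{h+p}}{h(h+1)\cdots(h+p)}+O(X^{h+p-\delta'}).
\end{align*}
Since $\psi$ is nondecreasing, the $p$th forward difference of $\psi_p$ with step $Y$ lies between $Y^p\psi(X)$ and $Y^p\psi(X+pY)$. Choosing $Y=X^{1-c}$ with $c=\delta'/(p+1)$, we find $\psi(X)=X^h/h+O(X^{h-c})$. The terms with $k\ge2$ contribute $O(X^{h/2}\log X)$, and partial summation finishes the proof.
\end{proof}

\subsection{Technical Lemmas}

We now view $L_s$ as acting on continuous functions on the disjoint union $\mathcal X$ of the closed cells. Restriction from $\HH_0$ to $\mathcal X$ is injective. By change of variables, $\int L_hf=\int f$.

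\begin{lemma}\label{lem:line}
The operator $L_h$ fixes a function $\rho\in\HH_0$ that is positive on $\mathcal X$. The only zero of $F_0$ with $\Re s\ge h$ is a simple zero at $h$.
\end{lemma}

\begin{proof}
We first claim that any ordering of the first $k$ coordinates of $\phi_u(y)$ can be forced by a word $u$ that is admissible for every cell. For $k=1$, take the empty word. For $k>1$, choose the first digit $a$ as follows. For $i<k$, put $a_i=0$ if $x_{i+1}<x_1$ is required, and give the other $a_i$ distinct positive values in the required order. Put $a_i=0$ for $k\le i<d$, and take $a_d$ larger than all the others. This digit belongs to every $A(\sigma)$. It forces the ordering once the first $k-1$ coordinates of its argument are suitably ordered, so the claim follows by induction.

Taking $k=d$, we see that the images $\phi_w(y)$ of any $y\in\mathcal X$ meet the closure of every cylinder. They are therefore dense in $\mathcal X$.

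Suppose $L_sf=f$, where $f\ne0$ is continuous and $\Re s\ge h$. Then $|f|\le L_{\Re s}|f|\le L_h|f|$, and integration shows that equality holds everywhere. If $f$ vanished at $y$, it would vanish at every $\phi_w(y)$. So $f$ has no zeros, and the second equality forces $\Re s=h$.

By the first equality, every term of $L_sf(y)$ has the same argument as $f(y)$. The branch with digit $(0,\dots,0,b)$ fixes $(\eps_b^{-1},\dots,\eps_b^{-d})$, where $\eps_b=b+\eps_b^{-d}\in(b,b+1)$. Hence $\eps_b^{i\Im s}=1$ for all $b\ge1$. As $\log(\eps_{b+1}/\eps_b)$ is positive and tends to $0$, we conclude that $s=h$.

The compact operator $L_h$ on $\HH_0$ preserves the integral, so it has a fixed vector $f\ne0$. Nonzero continuous fixed functions never vanish, so they span a space of dimension one. This space contains $|f|$, and we may normalize $f$ to a positive $\rho$ with $\int\rho=1$. The equation $(L_h-I)g=\rho$ has no solution, by integration. So the eigenvalue $1$ is algebraically simple. Its holomorphic perturbation has derivative $\int\rho\log x_1\,dx<0$ at $h$, and the zero of $F_0$ is simple.
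\end{proof}

Next we show that the vectors $\eta_w$ do not concentrate.

\begin{lemma}\label{lem:spread}
There is $\kappa>0$ such that, for all $n$, $\sigma$ and $\eta\in\R^d$,
\[
\sum_{w\in W_n(\sigma),\ |\eta_w-\eta|\le\theta^{n/2}}q_w^{-h}\le Ce^{-\kappa n}.
\]
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the set of words in the sum, and fix $y\in\Delta_\sigma$. The numbers $\ell_w(y)^{-h}\rho(\phi_wy)/\rho(y)\asymp q_w^{-h}$ form the law of a Markov chain that writes $w$ from right to left. At each step, both $\alpha=(0,\dots,0,1)$ and $\beta=(0,\dots,0,2h)$ have conditional probability at least some $c_1>0$.

Suppose $w=uv$ and $w'=u'v$ both lie in $\mathcal E$. Then
\[
(\eta_w,1)M_v^{-1}=\frac{q_u}{q_w}(\eta_u,1),
\]
and likewise for $w'$. By Lemma \ref{lem:contract}, $\|M_v^{-1}\|\le Cq_v^d$ and $q_w\le hq_uq_v$. Hence $|\eta_u-\eta_{u'}|\le C\theta^{n/2}q_v^h$. On the other hand, \eqref{eq:ratio} shows that the last coordinate of $\eta_u$ is at least $1/h$ if $u$ ends in $\alpha$, and at most $1/(2h)$ if $u$ ends in $\beta$.

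Put $Q=c\,\theta^{-n/(2h)}$ with $c$ small. We have shown that if $q_v\le Q$, then at most one of $\alpha v$ and $\beta v$ is a suffix of a word in $\mathcal E$. Note that $q_v$ does not decrease when $v$ is extended to the left. For $k\le n$, we separate words according to whether their suffix $v$ of length $k$ has $q_v\le Q$. The probability of $\mathcal E$ is then at most
\[
(1-c_1)^k+CQ^{-1/2}S_k(h-\tfrac12).
\]
By Lemma \ref{lem:sums}, this is exponentially small in $n$ when $k=\lfloor c_2n\rfloor$ and $c_2>0$ is small.
\end{proof}

The last lemma is an estimate of Dolgopyat type \cite{Dolgopyat}. We use the $L^2$ form of the argument, as Baladi--Vall\'ee \cite{BV} do for the Gauss map.

\begin{lemma}\label{lem:high}
There are $\delta,t_1>0$ such that $F_0(s)\ne0$ whenever $h-\delta\le\Re s\le h$ and $|\Im s|\ge t_1$.
\end{lemma}

\begin{proof}
Suppose $L_sf=f$ with $f\in\HH_0$. Put $t=\Im s$ and $M=\sup_{\mathcal X}|f|$, and assume $\delta$ is small and $|t|$ is large. Differentiating $f=L_s^kf$ gives
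\[
\sup|\nabla f|\le Ce^{C_0\delta k}\big(|t|M+\theta^k\sup|\nabla f|\big).
\]
Fixing $k$ large, we obtain $\sup|\nabla f|\le C|t|M$.

Choose $n$ with $\theta^n\le|t|^{-1}<\theta^{n-1}$. From $f=L_s^nf$, we have
\[
\int_{\Delta_\sigma}|f|^2=\sum_{w,w'\in W_n(\sigma)}\int_{\Delta_\sigma}e^{-it\Phi}\,G,
\]
where $\Phi=\log(\ell_w/\ell_{w'})$ and $G=(\ell_w\ell_{w'})^{-\Re s}(f\circ\phi_w)\overline{(f\circ\phi_{w'})}$. By our choice of $n$, both $|G|$ and $|\nabla G|$ are at most $CM^2(q_wq_{w'})^{-h+\delta}$.

The map $\eta\mapsto\eta/(1+\eta\cdot y)$ has inverse $\xi\mapsto\xi/(1-\xi\cdot y)$, and is bi-Lipschitz on $[0,1]^d$ uniformly for $y$ in the cube. Thus $|\nabla\Phi|\asymp|\eta_w-\eta_{w'}|$. The second derivatives of $\Phi$ are $O(|\eta_w-\eta_{w'}|)$. Integrating by parts along $\nabla\Phi/|\nabla\Phi|^2$, boundary term included, we get
\[
\Big|\int_{\Delta_\sigma}e^{-it\Phi}G\Big|\le CM^2(q_wq_{w'})^{-h+\delta}\min\Big(1,\frac1{|t|\,|\eta_w-\eta_{w'}|}\Big).
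\]

The pairs with $|\eta_w-\eta_{w'}|>\theta^{n/2}$ contribute at most $CM^2e^{2C_0\delta n}\theta^{n/2}$. For fixed $w'$, Lemma \ref{lem:spread} and the Cauchy--Schwarz inequality bound the sum of $q_w^{-h+\delta}$ over the remaining $w$ by $Ce^{-\kappa n/2}S_n(h-2\delta)^{1/2}$. With $\kappa_1=\frac12\min(\kappa,\log(1/\theta))$, it follows that
\[
\int_{\mathcal X}|f|^2\le CM^2e^{(2C_0\delta-\kappa_1)n}.
\]

Finally, we use $f=L_s^{2n}f$. For $y\in\overline{\Delta_\sigma}$, Cauchy--Schwarz gives
\[
|f(y)|^2\le S_{2n}(h-2\delta)\sum_{w\in W_{2n}(\sigma)}q_w^{-h}|f(\phi_wy)|^2 .
\]
The cylinders $\phi_w(\Delta_\sigma)$ are disjoint and have volume $\asymp q_w^{-h}$. On each of them, $|f|^2$ varies by at most $C|t|\theta^{2n}M^2\le C\theta^nM^2$. Therefore
\[
M^2\le Ce^{4C_0\delta n}\Big(\int_{\mathcal X}|f|^2+\theta^nM^2\Big)\le Ce^{(6C_0\delta-\kappa_1)n}M^2 .
\]
If $6C_0\delta<\kappa_1$ and $|t|$ is large, this forces $M=0$. So $1$ is not an eigenvalue of $L_s$.
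\end{proof}

\end{document}
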